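\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\theoremstyle{definition}
\newtheorem{df}[lma]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\JS}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Prob}{Prob}

\title[Amenable perturbations of tracially amenable actions]{Amenable perturbations of tracially amenable actions on classifiable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
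We prove that an action of a countable discrete group on a unital stably finite classifiable C*-algebra is tracially amenable if and only if it is pointwise approximately unitarily equivalent to an amenable action. Equivariant property (SI), which is known to be the exact difference between the two notions, can therefore always be gained without changing the invariant. A version of this equivalence holds without strict comparison or the UCT. We also show that every amenable affine action on a metrizable Choquet simplex is induced by an amenable action on a unital simple AF-algebra and, when the group is not amenable, by a second action on the same algebra that fails equivariant property (SI). In particular, every countable exact group acts amenably on a unital simple AF-algebra.
\end{abstract}
\maketitle

\section{Introduction}

Matui and Sato's property (SI) \cite{MS} is the standard device for turning estimates in tracial $2$-norms into estimates in the operator norm. Its equivariant form plays this role for actions on \emph{classifiable} C*-algebras, that is, simple separable nuclear $\JS$-stable C*-algebras satisfying the Universal Coefficient Theorem (UCT). Szab\'o showed that it holds for all amenable actions on these algebras \cite{Sza}. Gardella, Kranz and Vaccaro then proved that an action on a unital simple separable nuclear stably finite C*-algebra with strict comparison is amenable if and only if it is tracially amenable and has equivariant property (SI) \cite[Theorem B]{GKV}. They also built tracially amenable actions of free groups on simple AF-algebras without equivariant property (SI) \cite[Example A]{GKV}.

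It was not known at the time whether a non-amenable group can act amenably on any unital simple stably finite C*-algebra \cite[Problem D]{GGKNV}. Suzuki has recently shown that free groups can \cite{Suz}. His proof is a Baire category argument which uses the geometry of the tree, and it does not prescribe the trace space. In the meantime, Gardella has proved equivariant $\JS$-stability for amenable actions on unital classifiable C*-algebras \cite{Gar1} and, for groups with the Haagerup property, has classified the strongly outer ones in the stably finite case \cite{Gar2}. This makes it natural to ask which groups, and which actions on the invariant, actually occur.

An amenable action always induces an amenable action on the trace simplex. Our first result says that there is no other restriction on the group or on the action on traces.

\begin{thmintro}\label{thmA}
Let $G$ be a countable discrete group with an amenable affine action on a non-empty metrizable Choquet simplex $\Delta$. There are a unital simple AF-algebra $A$ with $T(A)\cong\Delta$ and actions $\alpha,\beta\colon G\to\Aut(A)$ with the following properties:
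\begin{enumerate}
\item both actions induce the given action on $\Delta$, and $\alpha_g$ is approximately unitarily equivalent to $\beta_g$ for every $g\in G$,
\item $\beta$ is amenable and strongly outer,
\item $\alpha$ is tracially amenable, fixes a state, and is conjugate to its tensor product with the identity on the universal UHF-algebra,
\item if $G$ is not amenable, then $\alpha$ has neither the weak containment property nor equivariant property (SI).
\end{enumerate}
\end{thmintro}

Theorem \ref{thmA} extends both Suzuki's theorem and \cite[Example A]{GKV} from free groups to all exact groups and all admissible trace simplices. The action $\beta$ is obtained from $\alpha$ through a general result comparing the two notions of amenability, which we now recall.

Let $\alpha$ be an action on a unital separable C*-algebra $A$. For finitely supported $\xi\colon G\to A$, write $\langle\xi,\xi\rangle=\sum_h\xi(h)^*\xi(h)$ and $(g\xi)(h)=\alpha_g(\xi(g^{-1}h))$.

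\begin{df}[Amenability]
The action $\alpha$ is \emph{amenable} if there are finitely supported $\xi_n\colon G\to A$ with $\langle\xi_n,\xi_n\rangle\le1$ such that $1-\langle\xi_n,\xi_n\rangle$, $a\xi_n-\xi_na$ and $g\xi_n-\xi_n$ tend to zero in norm, for all $a\in A$ and $g\in G$.
\end{df}

By \cite[Theorem 3.2]{OS}, this agrees with Anantharaman-Delaroche's definition \cite{AD}.

\begin{df}[Tracial amenability, \cite{GGKNV}]
If $T(A)\neq\emptyset$, the action $\alpha$ is \emph{tracially amenable} if the same holds with convergence in the uniform tracial $2$-norm.
\end{df}

Our main theorem removes equivariant property (SI) from the equivalence in \cite[Theorem B]{GKV}, at the cost of a modification that the classification invariant does not detect. Its first part also dispenses with strict comparison.

\begin{thmintro}\label{thmB}
Let $\alpha\colon G\to\Aut(A)$ be an action of a countable discrete group on a unital simple separable nuclear C*-algebra with $T(A)\neq\emptyset$. The following are equivalent:
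\begin{enumerate}
\item $\alpha$ is tracially amenable,
\item there are an amenable action $\beta$ on a unital simple separable nuclear $\JS$-stable C*-algebra $B$ and a unital equivariant embedding $(A,\alpha)\to(B,\beta)$ which is a $KK$-equivalence and induces a homeomorphism $T(B)\to T(A)$.
\end{enumerate}
If $A$ is classifiable, they are also equivalent to:
\begin{enumerate}
\item[(3)] there is an amenable action $\beta\colon G\to\Aut(A)$ such that $\beta_g$ is approximately unitarily equivalent to $\alpha_g$ for every $g\in G$.
\end{enumerate}
In \textup{(2)} and \textup{(3)}, the action $\beta$ can be chosen to be strongly outer.
\end{thmintro}

By Theorem \ref{thmA}, the passage from $\alpha$ to $\beta$ cannot be avoided for any non-amenable exact group. We record two consequences.

\begin{corintro}\label{corC}
\begin{enumerate}
\item A countable discrete group is exact if and only if it acts amenably on a unital simple AF-algebra.
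\item Let $A$ be unital, stably finite and classifiable. An action of a countable free group on the Elliott invariant of $A$ lifts to an amenable action on $A$ if and only if its action on $T(A)$ is amenable.
\end{enumerate}
\end{corintro}

The proof of Theorem \ref{thmB} starts from the same point as \cite{GKV}. Tracial amenability provides approximately equivariant, approximately central completely positive maps $\psi$ whose defect $e=1-\psi(1)$ is tracially small. In \cite{GKV} the defect is filled inside $A$, by means of property (SI). We fill it with new generators, subject to soft relations in the spirit of \cite{Bla,Exel}, and iterate. Convexity ensures that the new generators do not change the homotopy type.

For Theorem \ref{thmA} we use a Toeplitz flow, following the approach to realizing simplices in \cite{Wil,Dow}; see \cite{CCG} for Toeplitz flows of non-amenable groups. Gluing approximate orbits in a convex set by slowly varying cutoffs is an idea that appears, for trees, in \cite{Suz}, which builds on \cite{FSZ}.

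We do not treat non-unital algebras. We also leave open whether \emph{every} tracially amenable action of a non-amenable group on a classifiable C*-algebra has a non-amenable approximately inner perturbation. For free groups this follows from the argument of \cite[Example A]{GKV}, but for general groups we only obtain it for the algebras in Theorem \ref{thmA}.

\section{Preliminaries}

Throughout, $G$ is a countable discrete group with a proper integer-valued length function $|\cdot|$. We put $d(g,h)=|g^{-1}h|$ and $G_r=\{g\colon|g|\le r\}$. We abbreviate ``unital completely positive'' to u.c.p.\ and ``completely positive contractive'' to c.p.c.

An action of $G$ on a compact metrizable space $Y$ is \emph{amenable} if for all $r,\eps>0$ there is a continuous map $m\colon Y\to\Prob(G)$, with values supported in a fixed finite set, such that $\|m(gy)-gm(y)\|_1\le\eps$ for $y\in Y$ and $g\in G_r$. Integrating $m$ shows that the action on $\Prob(Y)$ is then amenable too. The group $G$ is exact precisely when it has such an action on a non-empty space \cite[Theorem 5.1.7]{BO}.

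Fix a free ultrafilter $\omega$ on $\N$. For a unital separable C*-algebra $A$, let $A_\omega$ be the norm ultrapower. If $T(A)\ne\emptyset$, let $A^\omega$ be its quotient by the ideal of sequences with $\lim_{n\to\omega}\sup_{\tau\in T(A)}\tau(a_n^*a_n)=0$. Suppose that $A$ carries an action and that there is a unital equivariant $*$-homomorphism $C(Y)\to A_\omega\cap A'$ for an amenable $G$-space $Y$. Then the action on $A$ is amenable, as one sees by lifting the images of the functions $m(\cdot)(h)^{1/2}$.

\begin{thm}[{\cite[Theorem 2.5]{GGKNV}}]\label{thm:tram}
An action on a unital separable C*-algebra $A$ with $T(A)\neq\emptyset$ is tracially amenable if and only if the induced action on $T(A)$ is amenable. In that case, every unital separable $G$-C*-algebra admits an equivariant u.c.p.\ map into $A^\omega\cap A'$.
\end{thm}

For simple $A$, such a map lifts to an equivariant c.p.c.\ map into $A_\omega\cap A'$, because the kernel of $A_\omega\to A^\omega$ is an equivariant $\sigma$-ideal; see the proof of \cite[Theorem B]{GKV}.

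We use the classification theorem in the following form. The \emph{total invariant} consists of total $K$-theory with the class of the unit, traces, Hausdorffized unitary algebraic $K_1$, and the natural maps between them.

\begin{thm}[\cite{CGSTW}]\label{thm:class}
Let $A$ and $B$ be unital classifiable C*-algebras. Every isomorphism of their Elliott invariants is induced by an isomorphism $A\to B$. Moreover, the total invariant gives a bijection between approximate unitary equivalence classes of unital embeddings $A\to B$ and morphisms of total invariants.
\end{thm}

Finally, let $D=\JS^{\otimes(G\times\N)}\cong\JS$, with the action $\delta$ given by left translation of the index in $G$. For unital separable $A$, the inclusion $A\to A\otimes D$ is a $KK$-equivalence and induces a homeomorphism on traces. Every action of the form $\alpha\otimes\delta$ is \emph{strongly outer}, meaning that no $g\ne1$ acts by an inner automorphism on the weak closure in the GNS representation of a trace that it fixes. Indeed, a fixed non-scalar element of $\JS$, placed in position $(1,n)$, gives a central sequence which $g$ displaces by a constant positive amount in every tracial $2$-norm.

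\section{Results and Examples}

We first prove Theorem \ref{thmB}, and then construct the actions in Theorem \ref{thmA}.

\subsection*{Making a tracially amenable action amenable}

Let $(A,\alpha)$ be as in Theorem \ref{thmB}, with $\alpha$ tracially amenable. By the last paragraph of the previous section, in proving (2) we may assume that $(A,\alpha)=(A_0\otimes D,\alpha_0\otimes\delta)$.

Fix a non-empty amenable compact metrizable $G$-space $Y$, for instance $T(A)$. Let $\gamma$ be the action on $C(Y)$, and let $(f_i)$ be a dense sequence in $C(Y)$. Put $Z=\Prob(Y)$, and define $\hat f\in C(Z)$ by $\hat f(z)=z(f)$. A u.c.p.\ map $\varphi$ on $C(Y)$ with commutative range gives a unital $*$-homomorphism on $C(Z)$ with $\hat f\mapsto\varphi(f)$, since composing $\varphi$ with a character yields a point of $Z$.

Call a sequence of c.p.c.\ maps $\psi_n\colon C(Y)\to A$ \emph{admissible} if
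\[
[\psi_n(f),a]\to0,\qquad[\psi_n(f),\psi_n(f')]\to0,\qquad\alpha_g(\psi_n(f))-\psi_n(\gamma_g(f))\to0
\]
in norm, for all $f,f'\in C(Y)$, $a\in A$ and $g\in G$. We need one such sequence to control traces and another to force simplicity. (Commutative invariant algebras in tracial relative commutants are also used in \cite{Gar1}.)

\begin{lma}\label{lem:seq}
Let $(z_j)$ be a dense sequence in $Z$.
\begin{enumerate}
\item There is an admissible sequence with $\sup_{\tau\in T(A)}\tau(1-\psi_n(1))\to0$.
\item There is an admissible sequence such that $\psi_n$ takes values in a unital commutative subalgebra $D_n\subseteq A$ which has characters $\chi_{n,1},\dots,\chi_{n,n}$ with $\chi_{n,j}\circ\psi_n=z_j$.
\end{enumerate}
\end{lma}

\begin{proof}
(1). Take an equivariant c.p.c.\ lift $C(Y)\to A_\omega\cap A'$ of a map as in Theorem \ref{thm:tram}. By the Choi--Effros theorem, it is represented by c.p.c.\ maps $\varphi_l\colon C(Y)\to A$. A subsequence has all the required properties except possibly asymptotic commutativity of the ranges. Using asymptotic centrality, choose $n\le l_1<\dots<l_n$ such that
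\[
\|[\varphi_{l_s}(f_i),\varphi_{l_t}(f_j)]\|\le1/n\qquad\text{for }s\ne t\text{ and }i,j\le n.
\]
Set $\psi_n=\frac1n\sum_s\varphi_{l_s}$. The other properties pass to these averages, and $\|[\psi_n(f_i),\psi_n(f_j)]\|\le(1+2\|f_i\|\|f_j\|)/n$ for $i,j\le n$.

(2). Choose pairwise orthogonal positive elements $h_0,\dots,h_n\in\JS$ of norm one. Write $h_j^{(g)}$ for the copy of $h_j$ in position $(g,n)$, and let $D_n$ be the unital commutative algebra generated by all these copies. For $1\le j\le n$, put
\[
m_j=h_j^{(1)}\prod_{0<|g|\le4n}h_0^{(g)}.
\]
The elements $\alpha_g(m_j)$, for $|g|\le2n$ and $1\le j\le n$, are pairwise orthogonal and have norm one. Define
\[
\psi_n(f)=\sum_{j=1}^n\sum_{|g|\le n}\Big(1-\frac{|g|}{n}\Big)\,(gz_j)(f)\,\alpha_g(m_j).
\]
This map is c.p.c., and orthogonality gives $\|\alpha_k(\psi_n(f))-\psi_n(\gamma_k(f))\|\le\|f\||k|/n$ for $k\in G_n$. Its range lies in the tensor factors indexed by $G\times\{n\}$, so the sequence is asymptotically central. For $\chi_{n,j}$, take any character with $\chi_{n,j}(m_j)=1$.
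\end{proof}

Let $P$ be the universal unital C*-algebra generated by a unital copy of $A$ and the ranges of u.c.p.\ maps $\zeta_g\colon C(Y)\to P$, for $g\in G$. It is separable, and it carries an action $\beta$ which extends $\alpha$ and satisfies $\beta_h(\zeta_g(f))=\zeta_{hg}(\gamma_h(f))$. Write $\zeta=\zeta_1$. There is an equivariant surjection
\[
\pi\colon P\to C:=A\otimes C(Z),\qquad\pi(a)=a\otimes1,\quad\pi(\zeta_g(f))=1\otimes\hat f.
\]
Let $(r_l)_{l\in\N}$ enumerate the elements
\[
[\zeta(f_i),a],\qquad[\zeta(f_i),\zeta(f_j)],\qquad\zeta_g(f_i)-\zeta(f_i),
\]
where $g\in G$ and $a$ runs through a countable dense subset of $A$. Let $P_k=P/I_k$ be the largest quotient of $P$ in which $\|\beta_g(r_l)\|\le1/k$ for all $l\le k$ and $g\in G$. Denote by $\|\cdot\|_k$ the corresponding seminorm on $P$. The ideals $I_k$ are invariant, increasing, and contained in $\ker\pi$.

\begin{lma}\label{lem:soft}
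\begin{enumerate}
\item For every $x\in P$ we have $\lim_k\|x\|_k=\|\pi(x)\|$.
\item The inclusion $A\to P_k$ is a homotopy equivalence, and there is a $*$-homomorphism $\kappa\colon P_k\to A$ which is the identity on $A$.
\end{enumerate}
\end{lma}

\begin{proof}
(1). Modulo $I=\overline{\bigcup_kI_k}$, all the $\zeta_g$ coincide with a single u.c.p.\ map whose range is commutative and commutes with $A$. This gives a $*$-homomorphism $C\to P/I$ inverse to the one induced by $\pi$. Hence $I=\ker\pi$, which proves (1).

(2). For $s\in[0,1]$, let $\kappa_s$ be the endomorphism of $P$ which fixes $A$ and satisfies
\[
\kappa_s(\zeta_g(f))=(1-s)\zeta_g(f)+s\,z_1(f)1.
\]
It multiplies each $\beta_g(r_l)$ by $1-s$ or by $(1-s)^2$, so it descends to $P_k$. The path $(\kappa_s)$ is point-norm continuous, and it joins the identity to the retraction $\kappa=\kappa_1$ onto $A$.
\end{proof}

Given a c.p.c.\ map $\psi\colon C(Y)\to A$, set $e=1-\psi(1)$. The map $\psi+e^{1/2}\zeta(\cdot)e^{1/2}$ is u.c.p. By universality, there is a unique equivariant endomorphism $\theta_\psi$ of $P$ which fixes $A$ and satisfies
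\[
\theta_\psi(\zeta(f))=\psi(f)+e^{1/2}\zeta(f)e^{1/2}.
\]
For $z\in Z$, we write $\ev_z\colon C\to A$ for evaluation at $z$.

\begin{lma}\label{lem:theta}
Let $(\psi_n)$ be admissible and let $x\in P$.
\begin{enumerate}
\item If $\pi(x)=0$, then $\|\pi\theta_{\psi_n}(x)\|\to0$.
\item For the sequence in Lemma \ref{lem:seq}(1), we have $\sup_{\tau\in T(P)}|\tau(\theta_{\psi_n}(x)-\kappa\theta_{\psi_n}(x))|\to0$.
\item For the sequence in Lemma \ref{lem:seq}(2), we have $\lim_{n\to\omega}\min_{z\in Z}\|\ev_z\pi\theta_{\psi_n}(x)\|=\|\pi(x)\|$.
\end{enumerate}
\end{lma}

\begin{proof}
Write $e_n=1-\psi_n(1)$.

(1). The elements $x$ with $\|\pi\theta_{\psi_n}(x)\|\to0$ form a closed invariant ideal. We have $\pi\theta_{\psi_n}(\zeta(f))=\psi_n(f)\otimes1+e_n\otimes\hat f$, so admissibility shows that this ideal contains every $r_l$. It therefore contains $\ker\pi$.

(2). Consider the elements $x$ for which $\theta_{\psi_n}(x)-\kappa\theta_{\psi_n}(x)$ tends to zero in $2$-norm, uniformly over $T(P)$. They form a C*-subalgebra containing $A$. For $x=\zeta_g(f)$ the difference equals
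\[
\alpha_g(e_n)^{1/2}\big(\zeta_g(f)-z_1(f)\big)\alpha_g(e_n)^{1/2},
\]
whose $2$-norm is at most $2\|f\|\sup_{\tau\in T(A)}\tau(e_n)^{1/2}$. So the subalgebra is all of $P$.

(3). Let $y_n\in Z$ attain the minimum. By (1), the maps $\ev_{y_n}\pi\theta_{\psi_n}$ induce a unital $*$-homomorphism $\Theta\colon C\to A_\omega$. The element $\Theta(1\otimes\hat f)$ is represented by $\psi_n(f)+y_n(f)e_n\in D_n$. Since $\chi_{n,j}(e_n)=0$, the character $\lim_{n\to\omega}\chi_{n,j}$ sends it to $\hat f(z_j)$. The $z_j$ are dense, so $\Theta$ is injective on $1\otimes C(Z)$. As $A$ is simple, $\Theta$ is injective, and hence isometric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Each of (2) and (3) identifies $T(A)$ equivariantly with the trace space of an amenable action. By Theorem \ref{thm:tram}, each implies (1).

(1) $\Rightarrow$ (2). We keep the notation above. Fix a dense sequence $(x_i)$ in $P$ and, by the Choi--Effros theorem, a u.c.p.\ section $\sigma\colon C\to P$ of $\pi$. We will choose integers $k_1<k_2<\cdots$ and endomorphisms $\theta_N$ of the form $\theta_\psi$. Put
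\[
X_N=\{\theta_{N-1}\cdots\theta_M(x_i)\colon i,M\le N\},
\]
where the composition is the identity if $M=N$. We require the following for all $x\in X_N$:
\begin{enumerate}
\item[(a)] $\|x-\sigma\pi(x)\|_{k_N}<1/N$, and $\|[x,\zeta(f_i)]\|_{k_N}<1/N$ for $i\le N$,
\item[(b)] $\theta_N(I_{k_N})\subseteq I_{k_{N+1}}$,
\item[(c)] if $N$ is even, there is $a\in A$ with $|\tau(\theta_N(x)-a)|<1/N$ for all $\tau\in T(P)$,
\item[(d)] if $N$ is odd, the image of $\theta_N(x)$ in any non-zero quotient of $P_{k_{N+1}}$ has norm at least $\|\pi(x)\|-1/N$.
\end{enumerate}

The elements appearing in (a) lie in $\ker\pi$. By Lemma \ref{lem:soft}(1), once $X_N$ is known, (a) holds for all large $k_N$.

Given $k_N$, we take $\theta_N=\theta_{\psi_n}$, using the first sequence of Lemma \ref{lem:seq} if $N$ is even and the second if $N$ is odd. By Lemma \ref{lem:theta}, we may choose $n$ so that:
\begin{itemize}
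\item $\|\pi\theta_N(r_l)\|<1/k_N$ for $l\le k_N$,
\item (c) holds, if $N$ is even,
\item $\|\ev_z\pi\theta_N(x)\|>\|\pi(x)\|-1/N$ for all $z\in Z$ and $x\in X_N$, if $N$ is odd.
\end{itemize}
By Lemma \ref{lem:soft}(1) and equivariance, (b) holds for all large $k_{N+1}$.

For (d), we may suppose that $c=\|\pi(x)\|-1/N$ is positive. Put $y=(|\theta_N(x)|-c)_+$. The element $\pi(y)$ is non-zero at every point of $Z$, so it is full in $C$. Hence there is a finite sum $\sum_iu_iyv_i$ in $P$ which $\pi$ maps to $1$. For large $k$ this sum is invertible in $P_k$, so $y$ survives in every non-zero quotient of $P_k$. This gives (d) for all large $k_{N+1}$, and completes the recursion.

Let $B=\varinjlim(P_{k_N},\theta_N)$, with limit action $\beta$, and let $j_N\colon P_{k_N}\to B$ be the canonical maps. We also apply $j_N$ to elements of $P$. The connecting maps fix $A$, so we obtain a unital equivariant embedding $\iota\colon A\to B$. The finite sets $j_N(X_N)$ increase, and their union is dense in $B$.

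\emph{Simplicity.} Let $J$ be a proper closed ideal of $B$, and let $b=j_N(x)$ with $x\in X_N$ and $N$ odd. Conditions (d) and (a) give
\[
\|b+J\|\ge\|\pi(x)\|-1/N\ge\|x\|_{k_N}-2/N\ge\|b\|-2/N.
\]
It follows that $B\to B/J$ is isometric, so $J=0$.

\emph{Traces.} By (c), two traces on $B$ that agree on $\iota(A)$ differ by at most $2/N$ on $j_N(X_N)$ for every even $N$. They are therefore equal. Conversely, let $\tau\in T(A)$. The traces on $P_{k_N}$ extending $\tau$ form a compact set, which contains $\tau\circ\kappa$. The inverse limit of these sets is non-empty, so $\tau$ extends to $B$. Thus $T(B)\to T(A)$ is a homeomorphism.

\emph{Amenability.} The u.c.p.\ maps $j_N\circ\zeta$ are asymptotically central in $B$ by (a). The relations defining $P_{k_N}$ show that they are asymptotically equivariant and have asymptotically commutative range. They therefore induce a unital equivariant $*$-homomorphism $C(Z)\to B_\omega\cap B'$. Since $Z$ is an amenable $G$-space, $\beta$ is amenable.

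\emph{Nuclearity.} Fix $M$. By (a), the map $j_M$ is the point-norm limit, as $N\to\infty$, of the maps $j_N\sigma\pi\theta_{N-1}\cdots\theta_M$. These are u.c.p.\ maps on $P_{k_M}$ which factor through the nuclear algebra $C$. Hence $j_M$ is a nuclear map.

Let $\rho$ be a unital representation of $B$ on a Hilbert space $\mathcal H$, and put $R=\rho(B)'$. Since $j_M$ is nuclear, the product map $P_{k_M}\odot R\to\mathcal B(\mathcal H)$ is continuous for the minimal tensor norm. By \cite[Proposition 3.6.5]{BO}, there is a u.c.p.\ map $\mathcal B(\mathcal H)\to\rho(j_M(P_{k_M}))'$ which is the identity on $R$. A point-ultraweak cluster point of these maps, as $M\to\infty$, is a conditional expectation onto $R$. Thus $R$ is injective, and so is $\rho(B)''$. As $\rho$ was arbitrary, $B$ is nuclear.

\emph{$KK$-equivalence.} For every separable C*-algebra $F$, there is a Milnor sequence in $E$-theory \cite[Chapter 7]{GHT}:
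\[
0\to{\varprojlim}^1E(SP_{k_N},F)\to E(B,F)\to\varprojlim E(P_{k_N},F)\to0.
\]
By Lemma \ref{lem:soft}(2), restriction to $A$ identifies both inverse systems with constant ones. Hence $\iota^*\colon E(B,F)\to E(A,F)$ is bijective for all $F$, so $\iota$ is invertible in $E$-theory. Since $A$ and $B$ are nuclear, $\iota$ is a $KK$-equivalence.

Finally, replace $(B,\beta)$ by $(B\otimes D,\beta\otimes\delta)$. This preserves all the properties above, and it makes the algebra $\JS$-stable and the action strongly outer.

(2) $\Rightarrow$ (3). Suppose that $A$ is classifiable, and let $\iota\colon A\to B$ be as in (2). Then $B$ satisfies the UCT, so it is classifiable. The map $\iota$ is invertible on total $K$-theory and on traces. It is also invertible on Hausdorffized unitary algebraic $K_1$, by the five lemma, because that group is naturally an extension of $K_1$ by the quotient of $\Aff T$ by the closure of the image of $K_0$.

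Write $\approx$ for approximate unitary equivalence. Theorem \ref{thm:class} gives a unital embedding $\iota'\colon B\to A$ with $\iota'\iota\approx\id_A$ and $\iota\iota'\approx\id_B$. Elliott's intertwining argument \cite[Corollary 2.3.4]{Ror} then yields an isomorphism $\Phi\colon A\to B$ with $\Phi\approx\iota$. For $g\in G$ we have
\[
\Phi\alpha_g\approx\iota\alpha_g=\beta_g\iota\approx\beta_g\Phi,
\]
so the action $g\mapsto\Phi^{-1}\beta_g\Phi$ satisfies (3).
\end{proof}

\subsection*{Prescribing the trace simplex}

Let $G$ and $\Delta$ be as in Theorem \ref{thmA}. Fix a dense sequence $(a_i)$ in the unit ball of $\Aff(\Delta)$, and put $\|\varphi\|=\sum_{i\ge1}2^{-i}|\varphi(a_i)|$ for $\varphi\in\Aff(\Delta)^*$. This norm metrizes $\Delta$, and $\|\tau\|\le1$ for $\tau\in\Delta$. Distances between finitely supported measures are taken in the $\ell^1$-norm.

The next lemma is a continuous, approximately equivariant substitute for the Choquet decomposition.

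\begin{lma}\label{lem:choquet}
Let $r,\eta>0$ and let $\mathcal S$ be a finite Borel partition of $\Delta$. There are a finite set $V\subseteq\Delta$ and a continuous affine map $\lambda\colon\Delta\to\Prob(V)$ with the following property. For all $\tau\in\Delta$ and $c\in G_r$, the measure $\lambda_c(\tau)=c_*\lambda(c^{-1}\tau)$ has barycenter within $\eta$ of $\tau$, and
\[
\sum_{S\in\mathcal S}|\lambda_c(\tau)(S)-\lambda(\tau)(S)|\le\eta.
\]
\end{lma}

\begin{proof}
Choose $k$ with $2^{1-k}\le\eta/2$. Take a finite Borel partition $(S_j)$ which refines every $c^{-1}\mathcal S$, and on whose members the functions $\tau\mapsto a_i(c\tau)$ oscillate by at most $\eta/4$, for $i\le k$ and $c\in G_r$. Pick $v_j\in S_j$ and let $V=\{v_j\}_j$.

To a tuple $p=(p_j)$ of non-negative affine functions with sum $1$, associate $\lambda(\tau)=\sum_jp_j(\tau)\delta_{v_j}$. Let $L(p)$ be the finite list of affine functions
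\[
\tau\mapsto\lambda_c(\tau)(a_i)-a_i(\tau),\qquad\tau\mapsto|\mathcal S|\big(\lambda_c(\tau)(S)-\lambda(\tau)(S)\big),
\]
for $i\le k$, $c\in G_r$ and $S\in\mathcal S$. It suffices to find a continuous $p$ with $\|L(p)\|_\infty\le\eta/2$.

Let $\nu_\tau$ be the unique probability measure on the extreme boundary of $\Delta$ with barycenter $\tau$. The map $\tau\mapsto\nu_\tau$ is affine and equivariant. Hence the tuple $p_j^0(\tau)=\nu_\tau(S_j)$ satisfies $\|L(p^0)\|_\infty\le\eta/4$; in fact, the functions of the second kind vanish.

Regard bounded affine functions as elements of $\Aff(\Delta)^{**}$, and let $\mathcal K$ be the convex set of continuous tuples. Since $\Delta$ is a simplex, $\Aff(\Delta)$ has the Riesz decomposition property. For $\varphi_j\in\Aff(\Delta)^*$, the Riesz--Kantorovich formula gives
\[
\sum_j\varphi_j(p_j^0)\le\Big(\bigvee_j\varphi_j\Big)(1)=\sup_{p\in\mathcal K}\sum_j\varphi_j(p_j).
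\]
So $p^0$ lies in the weak$^*$ closure of $\mathcal K$, and $L(p^0)$ lies in that of the convex set $L(\mathcal K)$. If $L(\mathcal K)$ missed the ball of radius $\eta/2$, some functional of norm one would be at least $\eta/2$ on it, and thus at $L(p^0)$. This is a contradiction.
\end{proof}

A \emph{field} is a map $x\colon G\to\Delta$, and $G$ acts on fields by $(gx)(h)=g\,x(g^{-1}h)$. We call $x$ \emph{$(R,\eps)$-slow} if
\[
\|g^{-1}(x(g)-x(h))\|\le\eps\qquad\text{whenever }d(g,h)\le R.
\]
Constant fields are slow for all parameters. If $q\colon\Delta\to\Delta$ is a Borel map with finite range, the \emph{rounding} of $x$ is the field $(qx)(g)=g\,q(g^{-1}x(g))$. Rounding is equivariant, and there are only finitely many possible \emph{patterns} $qx|_{G_R}$. We say that an equivariant map between spaces of functions on $G$ has \emph{radius $\ell$} if its output at $g$ depends only on its input on $gG_\ell$.

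The following lemma resamples a slow field so that the resulting pattern has a law depending affinely on the input. Its proof uses the familiar way of obtaining a random partition from property A, by minimizing random labels.

\begin{lma}\label{lem:sample}
Let $R\ge1$, $\eps\in(0,1)$ and $q$ be given. There are constants $R'\ge R$ and $\eps'>0$, a finite cyclic group $K$ with $|K|\ge1/\eps$, an equivariant map $\Psi\colon\Delta^G\times K^G\to\Delta^G$ of radius $R'$, and a continuous affine map $\Lambda$ from $\Delta$ to the probability measures on the patterns on $G_R$, such that the following hold whenever $x$ is $(R',\eps')$-slow:
\begin{enumerate}
\item $y=\Psi(x,u)$ is $(R,\eps)$-slow for every $u\in K^G$,
\item if $u$ has independent uniform entries, then the mean of $y(1)$ is within $\eps$ of $x(1)$, and the law of $qy|_{G_R}$ is within $\eps$ of $\Lambda(x(1))$.
\end{enumerate}
\end{lma}

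\begin{proof}
Put $\eta=\eps/7$, $\ell=\lceil R/\eta\rceil$, $W=R+\ell$ and $\eta_1=\eta/(8|G_W|)$. By amenability, there are $r$ and a continuous map $m\colon\Delta\to\Prob(G_r)$ with $\|m(g\tau)-gm(\tau)\|_1\le\eta_1$ for $g\in G_W$. Fix an integer $M\ge|G_r|/\eta_1$, and put $R'=W+r$.

Let $\mathcal S$ be the partition of $\Delta$ according to the pattern on $G_R$ of the corresponding constant field. Take $V$ and $\lambda$ from Lemma \ref{lem:choquet}, and let $\Lambda(\tau)$ be the law of this pattern under $\lambda(\tau)$. Choose $\eps'\le\eta$ such that $m$ varies by at most $\eta_1$, and $\lambda$ by at most $\eta$, between points at distance at most $\eps'$.

Next, choose an integer $p\ge1/\eps$ so large that:
\begin{itemize}
\item $M|G_W|$ independent uniform elements of $\{1,\dots,p\}$ are distinct with probability at least $1-\eta$,
\item there is a map $s\colon\Delta\times\{1,\dots,p\}\to V$ such that, for every $\tau$, the law of $s(\tau,\cdot)$ is within $\eta$ of $\lambda(\tau)$.
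\end{itemize}
Let $K$ be cyclic of order $p^{M+1}$. We identify $u(c)\in K$ with a tuple $(u_0(c),\dots,u_M(c))$ of elements of $\{1,\dots,p\}$.

Given a field $x$ and $u\in K^G$, define
\[
m_g=g\,m(g^{-1}x(g)),\qquad Q_g=\{(c,j)\in G\times\N\colon1\le j\le Mm_g(c)\}.
\]
If $u_j(c)$ has a unique minimizer $(c,j)$ in $Q_g$, set $c(g)=c$. Otherwise, leave $c(g)$ undefined. Put $v(c)=c\,s(c^{-1}x(c),u_0(c))$. Let $t(g)=0$ if $c(g)$ is undefined, and otherwise let
\[
t(g)=\min\big\{1,\ \ell^{-1}d\big(g,\{h\colon c(h)\text{ is undefined or differs from }c(g)\}\big)\big\}.
\]
Finally, set
\[
y(g)=\Psi(x,u)(g)=t(g)\,v(c(g))+(1-t(g))\,x(g).
\]
This map is equivariant and has radius $R'$. Suppose now that $x$ is $(R',\eps')$-slow.

(1). Let $d(g,h)\le R$. If $c(g)=c(h)=c$, then $|t(g)-t(h)|\le\eta$ and
\begin{equation}\label{eq:glue}
y(g)-y(h)=(t(g)-t(h))(v(c)-x(h))+(1-t(g))(x(g)-x(h)).
\end{equation}
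In all other cases, $t(g),t(h)\le\eta$. Either way, $\|g^{-1}(y(g)-y(h))\|\le4\eta+\eps'\le\eps$.

(2). For $g\in G_W$ we have $\|m_g-m_1\|_1\le2\eta_1$, and hence
\[
|Q_g\triangle Q_1|\le2\eta_1M+2|G_r|\le4\eta_1M.
\]
Also $|Q_1|\ge M/2$. So $\bigcap_{g\in G_W}Q_g$ makes up a proportion at least $1-\eta$ of $\bigcup_{g\in G_W}Q_g$. With probability at least $1-2\eta$, the minimizer over the union is unique and belongs to the intersection. On this event, $c(\cdot)$ is constant on $G_W$, so $y$ is constant on $G_R$, with value $v(c(1))$.

Both the event and the element $c(1)\in G_r$ are independent of $u_0$. For each $c\in G_r$, the law of $v(c)$ is within $2\eta$ of $\lambda_c(x(1))$, since $\|c^{-1}(x(c)-x(1))\|\le\eps'$. By Lemma \ref{lem:choquet}, both errors in (2) are at most $4\eta+2\eta+\eta=\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $G$ is infinite, since a finite group can be replaced by $G\times\mathbb Z$. Fix a sequence $(\tau_n)$ in $\Delta$ which has every point of $\Delta$ as a cluster point.

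\emph{Step 1: parameters.} Start with $R_1=1$ and $\eps_1=1/2$. Given $R_n$ and $\eps_n$, choose in turn:
\begin{itemize}
\item a Borel map $q_n\colon\Delta\to\Delta$ with finite range such that $\|g(q_n(\tau)-\tau)\|\le\eps_n/4$ for all $\tau\in\Delta$ and $g\in G_{R_n}$,
\item $R_n'$, $\eps_n'$, $K_n$, $\Psi_n$ and $\Lambda_n$ as in Lemma \ref{lem:sample}, applied to $(R_n,\eps_n/4,q_n)$,
\item $g_n\in G$ such that $r_n:=|g_n|/2\ge16R_n/\eps_n$,
\item an integer $R_{n+1}\ge R_n+R_n'+4r_n+1$,
\item a positive $\eps_{n+1}\le\min\{\eps_n',\eps_n/2\}$ such that $\Lambda_n$ varies by at most $\eps_n$ between points at distance at most $4\eps_{n+1}$.
\end{itemize}

Let $H=\bigoplus_n\bigoplus_GK_n$, on which $G$ acts by translation. Give $H$ the topology inherited from $\prod_nK_n^G$. We call $w_n\in K_n^G$ the $n$-th \emph{row} of $w\in H$. Let $H_n$ be the finite subgroup of elements supported in the rows $j<n$ and on the sites in $G_{R_n}$, and let $\pr_n\colon H\to H_n$ be the coordinate projection. Put
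\[
U_n=\{w\in H\colon w_n(1)\ne0\}.
\]
Every $H_{n+1}$-invariant mean on $H$ gives $U_n$ mass at least $1-\eps_n$.

\emph{Step 2: local maps.} Fix $n$ and $w\in H$, and let $S\subseteq G$ be the union of the supports of $w_1,\dots,w_n$. Call $c\in G$ an \emph{$n$-center} if
\[
\emptyset\ne S\cap cG_{3r_n}\subseteq cG_{r_n}.
\]
Set
\[
t_n(g)=\max\{0,\ 1-2\,d(g,\{n\text{-centers}\})/r_n\}.
\]
Suppose that $g$ is within distance $r_n$ of an $n$-center $c$. Let $j\le n$ be the largest index such that $w_j$ does not vanish identically on $gG_{2r_n}$, and let $F$ be the support of $w_j$ in that set. Put
\[
b_n(g)=\frac1{|F|}\sum_{f\in F}f\tau_j.
\]
Since $cG_{r_n}\subseteq gG_{2r_n}\subseteq cG_{3r_n}$, the function $b_n$ is constant on $cG_{r_n}$. For a field $x$, define
\[
\Phi_n^w(x)=q_n\big(t_nb_n+(1-t_n)\Psi_n(x,w_n)\big).
\]
The map $(x,w)\mapsto\Phi_n^w(x)$ is equivariant, has radius $R_n'+4r_n$, and involves only the rows $j\le n$.

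We claim that $\Phi^w_n$ sends $(R_{n+1},\eps_{n+1})$-slow fields to $(R_n,\eps_n)$-slow fields. Let $d(g,h)\le R_n$. Then $|t_n(g)-t_n(h)|\le\eps_n/8$, and $b_n(g)=b_n(h)$ unless $t_n$ vanishes at both points. As in \eqref{eq:glue}, the field inside the brackets is $(R_n,\eps_n/2)$-slow. Rounding adds at most $\eps_n/2$, which proves the claim.

\emph{Step 3: the fields $x_n$.} Let $w\ne0$. For large $N$ we have $w\in H_N$, and then every point of $G_{R_N}$ is an $N$-center. So the restriction of $\Phi_N^w(x)$ to $G_{R_N}$ does not depend on $x$. By the choice of the radii, the value of $\Phi_n^w\cdots\Phi_{N-1}^w(x)$ at $g$ depends only on $x|_{G_{R_N}}$ once $N\ge n+|g|$. Hence, for large $N$,
\[
x_n(w)(g):=\Phi_n^w\cdots\Phi_N^w(x)(g)
\]
depends neither on $x$ nor on $N$.

It follows that $x_n(w)=\Phi_n^w(x_{n+1}(w))$ and $x_n(gw)=gx_n(w)$. Starting from a constant field $x$ shows that $x_n(w)$ is $(R_n,\eps_n)$-slow. The value $x_n(w)(g)$ is unchanged if we alter $w$ outside the rows $j\le N$ and the sites in $G_{R_{N+1}}$, so it is a locally constant function of $w\in H\setminus\{0\}$. Let $x_n(0)$ be any field rounded by $q_n$; this choice will play no role.

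We also claim that
\begin{equation}\label{eq:flip}
x_n(w+h)|_{G_{R_n}}=x_n(w)|_{G_{R_n}}\qquad\text{for }w\in U_n\text{ and }h\in H_n.
\end{equation}
Let $N\ge n$ and $g\in G_{R_N}$. Every $c$ with $d(g,c)\le r_N/2$ satisfies $G_{R_n}\subseteq cG_{r_N}$. Since $w_n(1)\ne0$, adding $h$ does not affect whether such a $c$ is an $N$-center. The index $j$ in the definition of $b_N(g)$ is at least $n$, so $b_N(g)$ is unaffected as well. The same holds for $\Psi_N$, which reads only row $N$. Thus $\Phi_N^{w+h}(x)$ and $\Phi_N^w(x)$ agree on $G_{R_N}$ for all $x$, and they depend there only on $x|_{G_{R_{N+1}}}$. Downward induction from a large $N$ gives \eqref{eq:flip}.

\emph{Step 4: the basic estimate.} For a mean $\mu$ on $H$, put
\[
\xi_n(\mu)=\int x_n(w)(1)\,d\mu(w)\in\Delta.
\]
The integrand takes finitely many values. Suppose that $\mu$ is $H_{n+1}$-invariant and that $\mu(U_{n+1})\ge1-\eps_{n+1}$. We claim that:
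\begin{enumerate}
\item[(i)] $\|\xi_n(\mu)-\xi_{n+1}(\mu)\|\le2\eps_n$,
\item[(ii)] the law under $\mu$ of $(\pr_n(w),x_n(w)|_{G_{R_n}})$ is within $2\eps_n$ of the product of the uniform measure on $H_n$ with $\Lambda_n(\xi_{n+1}(\mu))$.
\end{enumerate}

First let $w$ be uniformly distributed in one coset of $H_{n+1}$ contained in $U_{n+1}$. By \eqref{eq:flip}, $x_{n+1}(w)$ agrees on $G_{R_{n+1}}$ with a single $(R_{n+1},\eps_{n+1})$-slow field $x$. The entries of $w$ in the rows $j\le n$ and on $G_{R_{n+1}}$ are independent and uniform.

If $t_n$ is non-zero somewhere on $G_{R_n}$, there is an $n$-center $c$ with $|c|<r_n$. Then $r_n<d(c,g_n)\le3r_n$, which forces $w_n(g_n)=0$. So, outside an event of probability at most $\eps_n/4$, the field $x_n(w)$ agrees on $G_{R_n}$ with $q_n\Psi_n(x,w_n)$. The latter is independent of $\pr_n(w)$.

By Lemma \ref{lem:sample}, on this coset the mean of $x_n(w)(1)$ is within $\eps_n$ of $x(1)$. Likewise, the law in (ii) is within $\eps_n$ of the product of the uniform measure with $\Lambda_n(x(1))$. Now integrate these coset averages against $\mu$, using that $\Lambda_n$ is affine. The complement of $U_{n+1}$ contributes an error of at most $2\eps_{n+1}\le\eps_n$. This proves (i) and (ii).

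For every $H$-invariant mean $\mu$, the limit $\xi(\mu)=\lim_n\xi_n(\mu)$ therefore exists, and $\|\xi(\mu)-\xi_n(\mu)\|\le4\eps_n$.

\emph{Step 5: the algebra.} Let $C(X)\subseteq\ell^\infty(H)$ be the C*-algebra generated by the $(H\rtimes G)$-translates of the indicator functions of the sets
\[
\{w\colon w_n(1)=k\}\qquad\text{and}\qquad E_{n,v}=\{w\in U_n\colon x_n(w)(1)=v\},
\]
for $n\in\N$, $k\in K_n$ and $v\in q_n(\Delta)$. The space $X$ is compact, metrizable and zero-dimensional.

All these functions are locally constant on $H$, including at $0$, because $U_n$ is a clopen set not containing $0$. Every non-zero projection in $C(X)$ therefore dominates a cylinder set, and finitely many $H$-translates of it cover $H$. So $H$ acts minimally on $X$. It also acts freely, since $X$ factors onto $\prod_nK_n^G$.

As $H$ is locally finite, $A_1=C(X)\rtimes H$ is a unital simple AF-algebra. Its traces correspond to the $H$-invariant states of $C(X)$. These are exactly the restrictions of the $H$-invariant means on $H$, because $H$ is amenable. The group $G$ acts on $A_1$ through its actions on $X$ and on $H$. It fixes $0\in H$, so it fixes the state obtained by composing the canonical expectation $A_1\to C(X)$ with evaluation at $0$.

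\emph{Step 6: the traces.} We show that $\xi$ induces an equivariant affine homeomorphism $T(A_1)\to\Delta$. For an $H$-invariant mean $\mu$ we have
\[
\Big\|\xi(\mu)-\sum_v\mu(E_{n,v})\,v\Big\|\le5\eps_n.
\]
So $\xi$ defines a continuous affine map on $T(A_1)$. For $|g|\le R_n$, equivariance and slowness of $x_n$ give $\|\xi_n(g\mu)-g\xi_n(\mu)\|\le\eps_n$. Hence $\xi$ is equivariant.

For injectivity, let $F$ belong to the $*$-algebra generated by the translates in Step 5. Then $F(w)$ is determined by finitely many entries of $w$ and finitely many values $x_k(w+h)(g)$. By \eqref{eq:flip} and the relations $x_k(w)=\Phi_k^w(x_{k+1}(w))$, for all large $n$ the function $F$ agrees on $U_n$ with a function $F_n$ of $(\pr_n(w),x_n(w)|_{G_{R_n}})$ satisfying $\|F_n\|_\infty\le\|F\|_\infty$. By (ii) and the choice of $\eps_{n+1}$, the number $\mu(F)$ is within $5\eps_n\|F\|_\infty$ of the integral of $F_n$ against the product of the uniform measure with $\Lambda_n(\xi(\mu))$. So $\xi(\mu)$ determines $\mu(F)$.

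For surjectivity, let $w^N\in H$ have exactly one non-zero entry, in row $N$ at the site $1$. Let $\mu_N$ be the uniform measure on $w^N+H_N$. On this coset, $1$ is an $N$-center and $x_N(w)(1)=q_N(\tau_N)$. The hypotheses of Step 4 hold for $\mu_N$ and every $n<N$, so
\[
\|\xi_n(\mu_N)-\tau_N\|\le4\eps_n\qquad\text{for }n<N.
\]
Given $\tau\in\Delta$, pass to a subsequence along which $\tau_N\to\tau$. Any weak$^*$ cluster point $\mu$ of the corresponding $\mu_N$ is $H$-invariant and satisfies $\xi(\mu)=\tau$.

\emph{Step 7: conclusion.} Let $A$ be the tensor product of $A_1$ with the universal UHF-algebra, and let $\alpha$ be the tensor product of the action above with the identity. Then $A$ is a classifiable AF-algebra, and $T(A)\cong\Delta$ equivariantly. By Theorem \ref{thm:tram}, $\alpha$ is tracially amenable, and (3) follows. Theorem \ref{thmB} provides an action $\beta$ satisfying (1) and (2).

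For (4) we argue as in \cite[Example A]{GKV}. An invariant state extends to a state on $A\rtimes_{\max}G$ which equals $1$ on the canonical unitaries. If the full and reduced crossed products agreed, then the trivial representation of $G$ would factor through $C^*_r(G)$, and $G$ would be amenable. So for non-amenable $G$, the action $\alpha$ fails weak containment. It is therefore not amenable \cite[Proposition 4.8]{AD}, and by \cite[Theorem B]{GKV} it does not have equivariant property (SI).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
(1). If $G$ is exact, choose an amenable compact metrizable $G$-space $Y$ and apply Theorem \ref{thmA} to $\Delta=\Prob(Y)$. Conversely, an amenable action on a unital simple AF-algebra induces an amenable action on its trace space, so $G$ is exact.

(2). Necessity follows from Theorem \ref{thm:tram}. For sufficiency, use Theorem \ref{thm:class} to lift each free generator to an automorphism of $A$. The resulting action is tracially amenable by Theorem \ref{thm:tram}. Theorem \ref{thmB} replaces it by an amenable action which induces the same action on the Elliott invariant.
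\end{proof}

\end{document}
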